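# Large-data scattering, eventual regularity and late-time tails for Skyrme and Adkins–Nappi wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geba, Nakanishi and Rajeev proved scattering in critical norms for small equivariant data in the Skyrme and Adkins–Nappi models. We treat data of arbitrary size and degree. For the Skyrme model we prove scattering in their critical Besov norm. For the energy-supercritical Adkins–Nappi model we prove soliton resolution for every weak solution of bounded energy, without the critical-norm bound assumed in earlier work. We also prove eventual regularity, and that every global strong solution scatters in the critical norm. For both models we prove the $t^{-5}$ late-time law, which Bizoń, Chmaj and Rostworowski predicted for the Skyrmion.

## 1. Introduction

After scaling out the coupling constants, the two equations are

$$(r^2+2\sin^2u)(u_{tt}-u_{rr})-2ru_r+\sin 2u\Big(1+u_t^2-u_r^2+\frac{\sin^2u}{r^2}\Big)=0,\tag{Sk}$$

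$$u_{tt}-u_{rr}-\frac2ru_r+\frac{\sin 2u}{r^2}+\frac{g(u)g'(u)}{r^4}=0,\qquad g(u)=u-\sin u\cos u.\tag{AN}$$

Their energies are

$$E=\int_0^\infty\Big[\frac{a(r,u)^2}{2}(u_t^2+u_r^2)+\sin^2u+\frac{d(u)^2}{2r^2}\Big]dr,$$

where $a=\sqrt{r^2+2\sin^2u}$, $d=\sin^2u$ for (Sk), and $a=r$, $d=g$ for (AN).

We normalize finite-energy maps by $u(t,0)=0$ and $u(t,\infty)=n\pi$, with degree $n\ge0$. Each model has a unique finite-energy static solution $Q$ of degree $n$ [MT, J, La, LR], and $Q=0$ if $n=0$. We regard

$$v=(u-Q)/r$$

as a radial function in $\dot H^1(\mathbb R^5)$. We write $\partial=\nabla_{t,x}$, $\Box=\partial_t^2-\Delta$, and $B=\dot B^{3/2}_{2,1}\cap L^2(\mathbb R^5)$. A *free wave* is a radial finite-energy solution of $\Box v_L=0$.

### Previous results

Geba, Nakanishi and Rajeev [GNR] treated $n=0$. They proved global existence and scattering when $\partial v(0)$ is small in $B$ for (Sk), or small in $H^1$ for (AN).

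For (Sk), Li [Li] proved global regularity for large $H^4$ data, and Geba and Grillakis [GG] lowered this to $H^s$, $s>7/2$. The strongest result is due to Jeong [J]. He proved global well-posedness in the energy space, persistence of $H^s$ regularity for $s>5/2$, and scattering to $Q$ **in the energy norm**. These statements do not include the endpoint space of [GNR], time-uniform bounds above the energy level, or a decay rate.

For (AN), the strongest results are due to Lawrie [La] for $n=0$ and to Lawrie and Rodriguez [LR] for all $n$. Call a solution *strong* if $\partial v\in C_tH^1$. They proved that a strong solution is global and scatters to $Q$ **provided that $\|\partial v(t)\|_{H^1}$ stays bounded**, and they verified this bound for data near $Q$. In [LR, Conjecture 1] they conjectured global regularity and unconditional scattering in the energy norm.

Bizoń, Chmaj and Rostworowski [BCR] predicted, by numerics and formal perturbation theory, that solutions of (Sk) approach the Skyrmion at the rate $t^{-5}$.

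### New results

**Theorem 1 (Skyrme, without smallness).** Let $n\ge0$ and let $\partial v(0)\in B$ be of any size. The global finite-energy solution of (Sk) satisfies $\partial v\in (C\cap L^\infty)(\mathbb R;B)$, and there are free waves $v_\pm$ with

$$\|\partial(v-v_\pm)(t)\|_B\to0\qquad(t\to\pm\infty).$$

A *weak solution* of (AN) is a continuous function on $[0,\infty)\times(0,\infty)$ that solves (AN) in distributions in $\{t,r>0\}$ and has $\operatorname{ess\,sup}_tE(t)<\infty$. It is *admissible* if it satisfies Leray's energy inequality: $E(t)\le E(s)$ for all $t\ge s$, for $s=0$ and for almost every $s>0$. Global strong solutions conserve energy, so they are admissible.

**Theorem 2 (Adkins–Nappi, unconditional soliton resolution).**

(a) All finite-energy data have an admissible weak solution. Every strong solution extends to one.

(b) For every weak solution, admissible or not, there is a free wave $v_L$ with $\|\partial(v-v_L)(t)\|_{L^2}\to0$ as $t\to\infty$.

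**Theorem 3 (Adkins–Nappi, regularity at late times).**

(a) Suppose that, outside some ball, the data are smooth and $\nabla\partial v(0)\in L^2$. For each admissible weak solution there is $T$ such that $v$ is $C^\infty$ in $\{t-|x|>T\}$, including the axis.

(b) Every strong solution on $[0,\infty)$ has $\sup_t\|\partial v(t)\|_{H^1}<\infty$, and $\|\partial(v-v_L)(t)\|_{H^1}\to0$.

Thus finite-time blow-up is the only possible obstruction to scattering in the critical norm.

**Theorem 4 (tails).** Let $u$ be a finite-energy solution of (Sk) or an admissible weak solution of (AN). Suppose that its data equal $(Q,0)$ or $(n\pi,0)$ for large $r$. Then for some $T,C$,

$$|u(t,r)-Q(r)|\le \frac{Cr}{(t+r)^2(t-r)^3}\qquad\text{when }t-r\ge T.$$

The limit $A(\sigma)=\lim_{r\to\infty}r(u(\sigma+r,r)-n\pi)$ exists, and, locally uniformly in $r$,

$$\lim_{t\to\infty}t^5\big(u(t,r)-Q(r)\big)=-\frac{64}{9}\Big(\int_{\mathbb R}A(\sigma)^3d\sigma\Big)\varphi(r).$$

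Here $\varphi$ solves the static equation linearized at $Q$, with $\varphi=O(r)$ at $0$ and $\varphi/r\to1$ at infinity. In particular, the rate $t^{-5}$ is exact whenever $\int A^3\ne0$.

We do not exclude finite-time blow-up for (AN), and we do not prove uniqueness of weak solutions. At small scales (AN) is the defocusing quintic wave equation on $\mathbb R^{1+5}$. For sufficiently high powers in place of the fifth, radial blow-up does occur [SWZ].

**Sources of ideas.** The transformation in §2 is Li's, and its subcritical character at the axis was observed by Jeong. Section 3 is a pointwise version of the channel-of-energy method [DKM, KLS]. Section 4 uses inward and outward energies as in Shen [Sh]. The quantity $\xi$ below is of Newman–Penrose type; see [LO] for such quantities in the study of tails. The main new step is Proposition 8, an $\varepsilon$-regularity argument for weak solutions of (AN).

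Implicit constants may depend on the solution.

## 2. A common normal form

### 2.1 The transformation

For $n\ge1$ we quote the following from [MT], [J, Lemma 2.1] and [LR, Theorem 2.1]: $Q'>0$, $Q=O(r)$ at $0$, and $|Q-n\pi|+r|Q'|=O(r^{-2})$ at infinity. The ODE then gives $Q^{(j)}=O(r^{-2-j})$ for all $j\ge1$. For (Sk), the first two references also give $(r^2+2\sin^2Q)Q'^2>2\sin^2Q+r^{-2}\sin^4Q$, and hence

$$2r^2Q'^2\ge\sin^2Q.\tag{2.1}$$

Set

$$h=\int_{Q(r)}^{u}a(r,y)\,dy,\qquad w=h/r^2.$$

For (AN), $w=v$. Both equations become

$$h_{tt}-h_{rr}+\frac{2h}{r^2}=N(r,h),\quad\text{equivalently}\quad \Box w=\mathcal N(x,w):=r^{-2}N(r,r^2w).\tag{2.2}$$

Here $N(r,0)=0$, and

$$N_h=\frac{\sin^2u}{r^2}\Big(3+\frac{r^4}{a^4}\Big)\ \text{ for (Sk)},\qquad N_h=\frac{4\sin^2u}{r^2}-\frac{(gg')'(u)}{r^4}\ \text{ for (AN)}.\tag{2.3}$$

To check this for (Sk), put $\psi=\int_0^ua\,dy$. The chain rule gives $\psi_{tt}-\psi_{rr}=-P$, where

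$$P=\frac{\sin2u}{a}\Big(1+\frac{\sin^2u}{r^2}\Big)+\int_0^u\frac{2\sin^2y}{a(r,y)^3}dy,\qquad \frac{\partial_uP}{a}=\frac2{r^2}-\frac{\sin^2u}{r^2}\Big(3+\frac{r^4}{a^4}\Big).$$

Now subtract the equation for $\psi_Q=\int_0^Qa\,dy$.

In both models,

$$\|h(t)\|_{\mathcal H}^2:=\int_0^\infty\Big(h_t^2+h_r^2+\frac{2h^2}{r^2}\Big)dr=c\|\partial w(t)\|_{L^2}^2\lesssim1.$$

For (Sk) this is in [J, §3]. For (AN) it is Hardy's inequality; the degree is constant in time because $ru_t\in L^\infty_tL^2_r$. It follows that $|h|\lesssim r^{1/2}$ and that $h$ is uniformly $\frac12$-Hölder in $(t,r)$. For (AN), $u$ is also bounded, since $\int|g(u)u_r|\,dr\le E$. We use $N$ only in this range.

Say that $K(x,f)$ is *of cubic type* if it is smooth, $K(x,0)=0$, and on each set $|f|\le M\langle r\rangle^{-3/2}$,

$$|\nabla_x^j\partial_f^kK|\lesssim\langle r\rangle^{-j-\frac32(3-k)}\qquad(0\le j\le3,\ 1\le k\le3).$$

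**Lemma 5.** Let $\nu=1$ for (Sk) and $\nu=4$ for (AN).

(a) For $r\le1$, $|N_h|+r|N_{hr}|\lesssim1+|w|^\nu$. For (AN), also $|\nabla_x\mathcal N_w|\lesssim(1+w^4)(1+rw^2)$.

(b) For $r\ge1$, $|N_h|+r|N_{hr}|\lesssim r^{-4}(|h|+r^{-1})^2$. For bounded $h$, $\frac12N_r+N/r=-\frac43h^3r^{-5}+O(r^{-6})$.

(c) $\mathcal N$ is of cubic type. So is $w-v$, as a function of either $(x,v)$ or $(x,w)$.

*Proof.* The function $\sin^2(ry)/r^2$ is smooth in $(x,y)$. So $u/r$ and $\psi/r^2$ are smooth functions of $x$ and of each other, and (2.3) is smooth in $(x,u/r)$. The bounded function $\psi_Q/r^2$ therefore solves a smooth semilinear elliptic equation in $\mathbb R^5\setminus\{0\}$. The singularity is removable, so $\psi_Q/r^2$, $Q/r$ and the functions in (c) are smooth.

For (AN), $N_h=\kappa_1(u)(u/r)^2+\kappa_2(u)(u/r)^4$ with $\kappa_i$ smooth and even. Differentiating and using $|\kappa_i'(u)|\lesssim|u|$ gives (a).

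For (Sk), $N_h$ is a Lipschitz function of $\sin^2u/r^2$. We have $\sin^2u\le|u\sin u|\lesssim|\psi|\lesssim|h|+r^2$. At fixed $h$, $a\,\partial_ru=\psi_Q'-\int_0^u(r/a)\,dy$, so $|r\partial_ru|\lesssim|u|+r$. These bounds give (a).

For $r\ge1$, put $\epsilon=r^{-2}$ and $z=r^{-1}\int_{n\pi}^ua\,dy=z_Q+h/r$, where $(r\partial_r)^jz_Q=O(r^{-2})$. By (2.3),

$$N=r^{-1}\big[\Gamma(\epsilon,z)-\Gamma(\epsilon,z_Q)\big],\qquad \Gamma=\tfrac43z^3+c\epsilon z^2+O(z^4),$$

with $\Gamma$ smooth. With either $h$ or $w$ held fixed, $\epsilon$, $z$ and their $r\partial_r$-derivatives are $O(r^{-2}+|h|/r)$. This proves (b), and (c) for $\mathcal N$. Finally, with $y=u-n\pi$, the difference $z-y$ is $\epsilon$ times a smooth function that vanishes to third order in $y$, or equivalently in $z$. So $w-v$ has the same form as $\mathcal N$. ∎

### 2.2 Identities along characteristics

Let $L=\partial_t+\partial_r$, $\underline L=\partial_t-\partial_r$, $\sigma=t-r$ and $\tau=t+r$. In $r>0$ we have $\underline LLh=f:=N-2h/r^2$, and $f$ is continuous. By d'Alembert's formula, $Lh$ is locally an $L^2$ function of $\tau$ plus a continuous function. The same holds for $\underline Lh$ with $\sigma$ in place of $\tau$.

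Thus $(h,h_t)\in C_t(H^1_{loc}\times L^2_{loc})$, and the energy bounds hold at every time. Finite speed of propagation and the local conservation laws hold in $r>0$, the latter by mollification. Since $|w|\lesssim r^{-3/2}$, a cutoff argument extends (2.2) across the axis whenever $\mathcal N\in L^1_{loc}$.

Define

$$b=Lh,\qquad \xi=\tfrac12Lb+\frac br,\qquad X=\frac{|h|}{r^2}+\frac{|b|}r.$$

With $b_0=b(0,\cdot)$,

$$b(t,r)=b_0(t+r)+\int_0^tf(t-s,r+s)\,ds.\tag{2.4}$$

Suppose that $b_0\in H^1(R,\infty)$. Then $b$ is continuous for $\tau>R$. In $\underline L\xi=\frac12Lf+f/r+b/r^2$ the terms not involving $N$ cancel. Hence, for $\tau>R$,

$$\xi(t,r)=\xi_0(t+r)+\int_0^tS(t-s,r+s)\,ds,\qquad S=\tfrac12N_hb+\tfrac12N_r+\frac Nr,\tag{2.5}$$

where $\xi_0=b_0'+b_0/r+\frac12f(0,\cdot)$. Also, since $2b_t=Lb+f$,

$$b_t+\frac br+\frac h{r^2}=\xi+\frac N2.\tag{2.6}$$

Lemma 5 gives

$$|S|\lesssim r(1+|w|^\nu)X\quad(r\le1),\qquad |S|\lesssim r^{-3}(|h|+r^{-1})^2X\quad(r\ge1).\tag{2.7}$$

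In particular, for $r\ge1$ and $\tau>R$ we have $|f|\lesssim r^{-3/2}$, $|b|\lesssim1$ and $|S|\lesssim r^{-3}$.

Finally, $L(r^2b)=2r^2\xi$. If $r^2b\to0$ where the outgoing ray through $(t,r)$ meets the axis, then

$$b=\frac2{r^2}\int_0^r\rho^2\xi\,d\rho,\qquad h=\int_0^rb\,d\rho,\qquad X\le\frac2{r^2}\int_0^r\rho|\xi|\,d\rho.\tag{2.8}$$

The integrands are evaluated at $(t-r+\rho,\rho)$.

## 3. Convergence away from the axis

**Proposition 6.** For every weak solution of (AN), $h(t,\cdot)\to0$ locally uniformly as $t\to\infty$. Moreover, there is a free wave $h_L/r^2$ such that $\|(h-h_L)(t)\|_{\mathcal H(r>\varepsilon)}\to0$ for each $\varepsilon>0$.

*Proof.* **Step 1: a first-order system.** Put

$$p=h_r+\frac hr,\quad m=\int_r^\infty h_t\frac{d\rho}\rho,\quad q=h_t-m,\quad F=N-\int_r^\infty N\frac{d\rho}\rho.$$

Integration by parts gives

$$\|h\|_{\mathcal H(r>\varepsilon)}^2=\int_\varepsilon^\infty(p^2+q^2)\,dr+\frac{h(\varepsilon)^2}\varepsilon+\varepsilon m(\varepsilon)^2.\tag{3.1}$$

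The map $(h,h_t)\mapsto(p,q)$ is an isometry from $\mathcal H$ onto $L^2\times L^2$. Its inverse is $h=r^{-1}\int_0^r\rho p$, $h_t=q-r^{-1}\int_0^rq$.

Since $h_{tt}=r(p/r)_r+N$, we have $p_t=q_r$ and $q_t=p_r+F$. Also $|F|\le C_\varepsilon r^{-5/2}$ for $r\ge\varepsilon$. Therefore $z_\pm=p\pm q$ satisfy

$$\begin{aligned}z_+(t,r)&=z_+(0,t+r)+\int_0^tF(t-s,r+s)\,ds,\\ z_-(t,r)&=G(t-r)+\int_0^\infty F(t+s,r+s)\,ds,\end{aligned}\tag{3.2}$$

for some function $G$. The integrals are $O(r^{-3/2})$ for $r\ge1$, so the energy bound gives $G\in L^2(\mathbb R)$.

**Step 2: limits are static.** Let $t_k\to\infty$. Along a subsequence, $h(t_k+\cdot,\cdot)$ converges locally uniformly to a solution $h^*$ on $\mathbb R\times(0,\infty)$. The first terms on the right of (3.2) tend to zero in $L^2_{loc}$. By dominated convergence,

$$\frac1r(rh^*)_r=p^*=\frac12\int_0^\infty\big[F^*(t-s,r+s)+F^*(t+s,r+s)\big]ds.\tag{3.3}$$

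For $r\ge1$, uniformly in $t$, this gives $|p^*|\lesssim r^{-3/2}$ and hence $|h^*|\lesssim r^{-1/2}$. Lemma 5(b) then gives $|F^*|\lesssim r^{-11/2}$ and $|p^*|\lesssim r^{-9/2}$. Thus

$$rh^*=c(t)+O(r^{-5/2}),\qquad c\text{ bounded}.$$

Average the identity $(rh^*)_{tt}=rp^*_r-p^*+rN^*$ against a smooth bump on $\rho<r<2\rho$ and let $\rho\to\infty$. This gives $c''=0$, so $c$ is constant.

Fix $\lambda$ and put $\delta(r)=\sup_{t,\ \rho\ge r}\rho|h^*(t+\lambda,\rho)-h^*(t,\rho)|$. Then $\delta(\infty)=0$. On $r\ge\varepsilon$ we now have $|N_h|\le C_\varepsilon r^{-6}$. So the corresponding differences of $F^*$ and $p^*$ are at most $C_\varepsilon r^{-7}\delta(r)$ and $C_\varepsilon r^{-6}\delta(r)$. By (3.3),

$$\delta(r)\le C_\varepsilon\int_r^\infty\rho^{-5}\delta(\rho)\,d\rho.$$

Gronwall's inequality gives $\delta=0$. Hence $Q+h^*/r$ is a static solution of degree $n$, and it has finite energy by lower semicontinuity. Uniqueness gives $h^*=0$, which proves the first assertion.

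**Step 3: radiation.** For free waves, $p$ and $q$ solve $p_t=q_r$, $q_t=p_r$ on the whole line, with $p$ odd and $q$ even. So there is a free wave $h_L/r^2$ with $z_-=G(t-r)$ and $z_+=-G(t+r)$.

By Step 2 and dominated convergence, the integrals in (3.2) tend to zero in $L^2(\varepsilon,\infty)$. So do $z_+(0,t+\cdot)$ and $G(t+\cdot)$.

For a test function $\theta$, the quantity $\int h\theta\,dr$ tends to zero and has bounded second derivative in $t$. Hence $h_t\rightharpoonup0$ in $L^2$, and $m(t,\varepsilon)\to0$. The same holds for $h_L$, whose local energy tends to zero. Apply (3.1) to $h-h_L$. ∎

## 4. The axis: proof of Theorem 2

For (AN), $\psi=ru$ solves $\psi_{tt}-\psi_{rr}+W_\psi=0$, where

$$W(r,\psi)=\sin^2u+\frac{g(u)^2}{2r^2},\qquad u=\psi/r.$$

Put $k=\frac12(\psi_t^2+\psi_r^2)$, $e=k+W$, $j=-\psi_t\psi_r$, and $D=-\partial_rW$ at fixed $\psi$. Then $|j|\le k$, and in $r>0$,

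$$e_t+j_r=0,\qquad j_t+(k-W)_r=D.\tag{4.1}$$

The integral $\int_0^\rho e\,dr$ equals the energy in $r<\rho$ plus $\frac12\rho u(t,\rho)^2$.

We have $rD=u\sin2u+r^{-2}(g^2+ugg')$ and $ugg'\ge0$. Therefore, for some $r_0\in(0,1)$,

$$W\ge\tfrac34u^2,\qquad rD\ge\tfrac32W\qquad(r\le r_0).\tag{4.2}$$

For $|u|\le\frac12$ this follows from $\sin^2u\ge\frac34u^2$ and $u\sin2u\ge\frac32\sin^2u$. For $|u|\ge\frac12$ it follows from $|g|\gtrsim|u|$, if $r_0$ is small.

**Proof of (b).** Let $2\varepsilon\le r_0$. Let $\chi$ equal $1$ on $(0,\varepsilon]$, decrease linearly to $0$ at $2\varepsilon$, and vanish afterwards. For $\rho\le\varepsilon$ put $\chi_\rho=\min(r/\rho,\chi)$, and let $\gamma(t)=\varepsilon^{-1}\int_\varepsilon^{2\varepsilon}e\,dr$.

We may test (4.1) against $\chi_\rho$. To see this, replace $r/\rho$ by $(r-\delta)_+/\rho$ and let $\delta\downarrow0$, using monotone convergence for the $D$ term. By (4.2) and $k\pm j\ge0$, the following hold in integrated form between any two times:

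$$\frac d{dt}\int\chi_\varepsilon j\,dr\ge\frac1{2\varepsilon}\int_0^\varepsilon e\,dr-\gamma,\qquad \frac d{dt}\int\chi_\rho(j\pm e)\,dr\ge-2\gamma.\tag{4.3}$$

Proposition 6 gives $\limsup_{t\to\infty}\gamma(t)\lesssim\varepsilon^2$. The first inequality therefore yields

$$\limsup_{t\to\infty}\int_{t-1}^{t+1}\int_0^{2\varepsilon}e\,dr\,dt'\lesssim\varepsilon.$$

Let $\rho\to0$ in the second inequality. The quantities $I_\pm=\int\chi(e\pm j)\,dr$ then satisfy $I_+'\ge-2\gamma$ and $I_-'\le2\gamma$. Compare $I_+(t)$ with its average on $[t,t+1]$, and $I_-(t)$ with its average on $[t-1,t]$. Adding the results gives

$$\limsup_{t\to\infty}\int_0^\varepsilon e(t,r)\,dr\lesssim\varepsilon.$$

By (4.2), the same bound holds for $\|h\|^2_{\mathcal H(r<\varepsilon)}$. Combine this with Proposition 6 and let $\varepsilon\to0$. ∎

**Proof of (a).** Solve (AN) on $r>\delta$ with $u(t,\delta)=0$, using the given initial velocity and the initial position $u(0,r)\min(1,(r-\delta)/\delta)$. This one-dimensional semilinear problem has a global energy-conserving solution $u^\delta$, because the energy bounds $\|u^\delta\|_\infty$. Extend $u^\delta$ by zero to $r<\delta$. Its energy tends to $E(0)$ as $\delta\to0$.

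Along a subsequence, $u^\delta$ converges locally uniformly to a weak solution $u$ with the given data. Its first derivatives converge weakly in $L^2_{loc}$ at each time. By (2.4), $Lu^\delta-Lu\to0$ locally uniformly.

Fix $s<t$ and $\rho>0$. The flux $\Phi$ through the outgoing segment from $(s,\rho)$ to $(t,\rho+t-s)$ is the integral of $\frac12r^2(Lu)^2+W$. Hence $\Phi^\delta\to\Phi$. The energy identities on the two sides of this segment are

$$E^\delta(t;r<\rho+t-s)=E^\delta(s;r<\rho)+\Phi^\delta,\qquad E(t;r>\rho+t-s)=E(s;r>\rho)-\Phi.$$

By lower semicontinuity,

$$E(t)\le E(s)+\liminf_{\delta\to0}E^\delta(s;r<\rho).\tag{4.4}$$

The first inequality in (4.3) also holds for $u^\delta$, since the boundary term at $r=\delta$ is $\frac12\chi_\varepsilon\psi_r^2\ge0$. For $J(\varepsilon)=\int_0^T\int_0^\varepsilon e^\delta$, it gives $3J(\varepsilon)\le2J(2\varepsilon)+C\varepsilon$. Iterating, $J(\varepsilon)\le C_T\varepsilon^{1/2}$ uniformly in $\delta$.

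By Fatou's lemma and monotonicity in $\rho$, the last term of (4.4) tends to zero with $\rho$ for almost every $s$. It also does so for $s=0$. Thus $u$ is admissible.

Finally, suppose that a strong solution has lifespan $T_+<\infty$. By d'Alembert's formula it has a limit in $H^1_{loc}\times L^2_{loc}(r>0)$ at $T_+$, with energy at most $E(0)$. Continue it by an admissible solution with these data. ∎

## 5. Pointwise bounds at the axis

From now on we use that $h(t,\cdot)\to0$ locally uniformly in both models. For (Sk) this follows from Jeong's scattering theorem [J, Theorem 1.3].

**Proposition 7.** Consider a finite-energy solution of (Sk). Suppose that $b_0\in H^1(R,\infty)$ and $\xi_0\in L^\infty(R,\infty)$. Then $X\lesssim1$ for $r\le1$ and all large $t$. If $R=0$ and $X(0,\cdot)$ is bounded, this holds for all $t\ge0$.

*Proof.* Work in $r\le1$, $\tau>R$. Since $|w|\lesssim r^{-3/2}$, we have $|f|\lesssim r^{-3/2}$ and $|S|\lesssim r^{-1/2}X$. By (2.4), $|b|\lesssim r^{-1/2}$. So $X\lesssim r^{-3/2}$, and (2.8) applies.

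If $X\lesssim r^{-\theta}$ for $\tau>T$, then (2.5) gives $|\xi|\lesssim1+\int_r^1\rho^{-1/2-\theta}d\rho$ there. By (2.8), the same bound holds for $X$ when $\tau>T+2$. Apply this four times, with exponents $\frac32\to1\to\frac12\to\frac14\to0$.

If $R=0$, outgoing rays that start on $t=0$ contribute an additional $O(\sup X(0,\cdot))$, and no time is lost. ∎

**Proposition 8.** Consider an admissible weak solution of (AN) with $b_0\in H^1(R,\infty)$ for some $R$. There are $T$ and $0\le\mu\in L^2(\mathbb R)$ such that

$$X(t,r)\lesssim\min\big(r^{-1/2},\,1+\mu(t)\big)\qquad(r\le1,\ \text{a.e. }t\ge T).$$

If $\xi_0$ is bounded, or locally bounded, for large $r$, then $\mu$ has the same property.

*Proof.* Note that $\xi_0$ is square integrable near infinity. By (2.4), (2.5) and dominated convergence,

$$X(t,r)\to0,\qquad \xi(t,r)-\xi_0(t+r)\to0\tag{5.1}$$

as $t\to\infty$, locally uniformly in $r>0$.

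**Step 1: a Lyapunov functional at each scale.** Fix $\rho\le r_0$. For $t>R$ put $\beta(t)=L\psi(t,\rho)$ and

$$\Lambda(t)=\int_0^\rho\Big(e-\frac r\rho j\Big)dr+\frac\rho2\beta^2.$$

Since $|j|\le e$,

$$\frac12\int_0^{\rho/2}e\,dr+\frac\rho2\beta^2\le\Lambda\le2\int_0^\rho e\,dr+\frac\rho2\beta^2.\tag{5.2}$$

We have $\psi=h+rQ$ and $Q=O(r)$. So (2.6) gives, at $r=\rho$,

$$\zeta:=\beta'+\frac{\beta+u}\rho=\xi+\frac N2+O(1).$$

The energy balance in $r>\rho$ is exact. Admissibility therefore gives $\frac d{dt}\int_0^\rho e\le-j(t,\rho)$ in distributions. By (4.1) and (4.2),

$$\frac d{dt}\int_0^\rho\frac r\rho j\,dr\ge\frac1{2\rho}\int_0^\rho e\,dr-(k-W)(t,\rho).$$

At $r=\rho$ we have $k-j=\frac12\beta^2$ and $W\ge\frac34u^2$. Consequently,

$$\Lambda'\le-\frac1{2\rho}\int_0^\rho e\,dr-\frac12\beta^2-\beta u-\frac34u^2+\rho\beta\zeta.$$

Use $-\beta u-\frac34u^2\le\frac13\beta^2$ and $\rho\beta\zeta\le\frac1{24}\beta^2+6\rho^2\zeta^2$. With (5.2), this gives

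$$\Lambda'\le-\frac{\Lambda}{4\rho}+6\rho^2\zeta^2.\tag{5.3}$$

**Step 2: induction on scales.** Let $\eta>0$ be small. Implicit constants in this step do not depend on $\eta$. Put $r_1=\eta^{10}$ and $r_i=2^{1-i}r_1$. We prove for $i\ge2$ that

$$X\le\eta r^{-1/2}\qquad\text{when }r_i\le r\le r_1,\ \tau\ge T_i,\tag{5.4}$$

where $T_{i+1}=T_i+2\sqrt{r_i}$.

By (5.1), we can choose $T_2$ so that (5.4) holds for $i=2$. We also arrange that $\int_{T_2}^\infty\xi_0^2\le\eta^{10}$, and that $|\xi-\xi_0(\tau)|\le1$ on $r=r_1$, $\tau\ge T_2$.

Assume (5.4). In its region, (2.7) gives $|S|\lesssim1+\eta^5r^{-3/2}$. By (2.5) and Lemma 5(a),

$$|\xi|+|N|\lesssim|\xi_0(\tau)|+\eta^5r^{-1/2}.\tag{5.5}$$

Here we used $1\le\eta^5r^{-1/2}$.

Take $\rho=r_i$ or $\rho=2r_i$. For $t\ge T_i$, the energy bound and (5.4) give $\Lambda\lesssim1$. Integrating (5.3), we obtain for almost every $t\ge T_i+\sqrt{r_i}$

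$$\Lambda(t)\lesssim \exp\big(-1/(8\sqrt{r_i})\big)+\eta^{10}\rho^2\lesssim\eta^{10}r_i^2.$$

Now use (5.2), the bound $\psi^2\le2r\int_0^re$, and continuity. For all $t\ge T_i+\sqrt{r_i}$,

$$|h(t,r)|\lesssim\eta^5r_i^{3/2}\quad(r\le r_i),\qquad |b(t,r_i)|\lesssim\eta^5r_i^{1/2}.$$

On $r_{i+1}\le r\le r_i$ it follows that $|f|\lesssim\eta^5r^{-1/2}$. Integrating $\underline Lb=f$ inward from $r_i$ gives $X\le C\eta^5r^{-1/2}$ there, for $\tau\ge T_{i+1}$. This closes the induction when $C\eta^4\le1$.

Since $T_\infty=\lim T_i$ is finite, (5.4) and (5.5) hold for all $r\le r_1$, $\tau\ge T_\infty$. In particular, (2.8) is valid when $\sigma\ge T_\infty$.

**Step 3: improving the scale-invariant bound.** Let $\mathcal M$ be the Hardy–Littlewood maximal operator, and set

$$\mu=\big(\mathcal M(|\xi_0|^{3/2}1_{(T_\infty,\infty)})\big)^{2/3}\in L^2,\qquad \Pi(\tau)=1+\mu(\tau)+|\tau-T_\infty|^{-1/2}.$$

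By the Coifman–Rochberg theorem [CR], $\Pi$ is an $A_1$ weight. That is, its average on any interval is at most an absolute constant times its essential infimum there.

Let $\Omega=\{\sigma\ge T_\infty,\ r\le r_1\}$ and $\omega(r)=\min(1,\sqrt{r/\varepsilon})$. By (5.5),

$$M_\varepsilon=\operatorname*{ess\,sup}_\Omega\frac{\omega(r)|\xi|}{\Pi(\tau)}<\infty.$$

For $\rho\le r$ we have $\rho\,\omega(r)/\omega(\rho)\le r$. So (2.8) gives, almost everywhere in $\Omega$,

$$\omega(r)X(t,r)\le\frac{M_\varepsilon}r\int_{t-r}^{t+r}\Pi\le CM_\varepsilon\min\big(\Pi(t),\Pi(t+r)\big).\tag{5.6}$$

Follow an incoming ray backward from $(t,r)$ to the boundary of $\Omega$. There (5.5) gives $|\xi|\lesssim\Pi(\tau)$. Along the ray, $|S|\lesssim\rho X+\rho X^5$ and

$$X\le\min\big(\eta\rho^{-1/2},\,Y/\omega(\rho)\big),\qquad Y=CM_\varepsilon\Pi(\tau).$$

The term $\rho X$ contributes $O(r_1^2Y)$ to $\omega(r)\int|S|\,d\rho$. For the term $\rho X^5$, we split the integral as in Hedberg's inequality. The ranges $\rho\ge\varepsilon$ and $r<\rho<\varepsilon$ contribute at most

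$$\int_0^\infty\rho\min(\eta\rho^{-1/2},Y)^5d\rho=\tfrac52\eta^4Y\qquad\text{and}\qquad \eta^4Y\int_r^\infty\sqrt{\frac r\rho}\,\frac{d\rho}\rho=2\eta^4Y.$$

Thus $M_\varepsilon\le C+C\eta^4M_\varepsilon$. For small $\eta$, $M_\varepsilon$ is bounded independently of $\varepsilon$. Let $\varepsilon\to0$ in (5.6), and use (5.1) for $r_1\le r\le1$. The last assertion follows from the definition of $\mu$. ∎

**Proof of Theorem 3(a).** By Proposition 8, $v=w$ is locally bounded in $\mathcal C=\{t-|x|>T\}$ for large $T$. Apply $L$ repeatedly to (2.4). By induction, every $L^kh$ is continuous where $r>0$ and $\tau$ is large. Since $w$ is also radial, its wave front set in $\mathcal C\setminus\{x=0\}$ contains only multiples of $dt-dr$. These covectors correspond to outgoing radial rays.

Every null line meets the convex set $\mathcal C$ in an interval. If this interval is nonempty, it contains a point off the axis where the line is not outgoing radial. Indeed, a radial null line that meets $\mathcal C$ crosses the axis inside $\mathcal C$, and it is incoming just before.

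Suppose that $w\in H^s_{loc}(\mathcal C)$ for an integer $s\ge1$. Moser's estimate gives $\Box w=\mathcal N\in H^s_{loc}(\mathcal C)$. By Hörmander's theorem [H, §26.1], microlocal $H^{s+1}$ regularity then propagates along null bicharacteristics. Together with elliptic regularity off the characteristic set, this gives $w\in H^{s+1}_{loc}(\mathcal C)$. Induction from $s=1$ completes the proof. ∎

## 6. The linearized equation

Put $V(r)=N_h(r,0)=O(\langle r\rangle^{-6})$ and $H=-\Delta-V$, acting on radial functions on $\mathbb R^5$.

**Lemma 9.** $H$ has no eigenvalue in $(-\infty,0]$.

Linear stability is known for (AN) [LR] and for the degree-one Skyrmion [CDSS]. For (Sk), the proof below is an infinitesimal version of the inverse-profile argument in [MT, J].

*Proof.* If $n=0$, then $V=0$. Let $n\ge1$. The first equation in (2.2) is the Euler–Lagrange equation divided by $a$. Hence, for radial $\phi\in C_c^\infty(\mathbb R^5\setminus0)$, $\langle H\phi,\phi\rangle$ is a fixed positive multiple of the second variation $E''$ at $Q$ in the direction $\vartheta=r^2\phi/a(r,Q)$.

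For (AN), apply $r\partial_r$ to the static equation. This shows that the operator associated with $E''$ maps $rQ'$ to $2r^{-2}(gg')(Q)$. Writing $\vartheta=rQ'\eta$, we get

$$E''=\int\Big(r^4Q'^2\eta'^2+\frac{2Q'}r(gg')(Q)\,\eta^2\Big)dr.$$

For (Sk), write $\vartheta=-Q'\eta$ and $s=\sin Q$. Since $Q$ is critical, we may compute $E''$ along the family $Q_\epsilon(r+\epsilon\eta(r))=Q(r)$. Its energy is

$$\int\Big[\frac{((r+\epsilon\eta)^2+2s^2)Q'^2}{2(1+\epsilon\eta')}+\Big(s^2+\frac{s^4}{2(r+\epsilon\eta)^2}\Big)(1+\epsilon\eta')\Big]dr.$$

Differentiating twice and using (2.1),

$$E''=\int\Big[Q'^2(\eta-r\eta')^2+2s^2Q'^2\eta'^2+\frac{s^4}{r^2}\Big(\frac{3\eta^2}{r^2}-\frac{2\eta\eta'}r\Big)\Big]dr\ge\int\frac{2s^4\eta^2}{r^4}dr.$$

In both models, $\langle H\phi,\phi\rangle\ge\int\varrho\phi^2$ for a fixed weight $\varrho$ that is positive almost everywhere. By density and Fatou's lemma, this holds for all radial $\phi\in H^1$. ∎

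On a time interval starting at $t_0$, define

$$\|\phi\|_{LE}=\|\partial\phi\|_{L^\infty L^2}+\|\langle r\rangle^{-1}\partial\phi\|_{L^2L^2}+\|r^{-3/2}\phi\|_{L^2L^2},\qquad LE^*=L^1L^2+\langle r\rangle^{-1}L^2L^2.$$

The classical Morawetz estimate on $\mathbb R^{1+5}$ is

$$\|\phi\|_{LE}\lesssim\|\partial\phi(t_0)\|_{L^2}+\|\Box\phi\|_{LE^*}.\tag{6.1}$$

It follows from the multipliers $\partial_t$, $\partial_r+\frac2r$ and $\frac r{1+r}(\partial_r+\frac2r)$; see [MS]. Applying it to time cutoffs of $\Box\phi$ shows that $\phi$ scatters in energy if $\Box\phi\in LE^*([t_0,\infty))$.

For radial $\phi$ we also have

$$\|\phi\|_{LE}\lesssim\|\partial\phi(t_0)\|_{L^2}+\|(\Box-V)\phi\|_{LE^*}.\tag{6.2}$$

Indeed, there are no zero resonances in dimension five. Lemma 9 and the limiting absorption principle [Ag, Je] therefore give

$$\sup_{z\notin[0,\infty)}\|\langle r\rangle^{-2}(H-z)^{-1}\langle r\rangle^{-2}\|_{L^2_{rad}\to L^2_{rad}}<\infty.$$

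Let $\phi_0$ have the data of $\phi$ and solve $\Box\phi_0=(\Box-V)\phi$. Then $(\Box-V)(\phi-\phi_0)=V\phi_0$. Plancherel's theorem in time gives $\|\langle r\rangle^{-2}\phi\|_{L^2L^2}\lesssim\|\phi_0\|_{LE}$. This bounds $V\phi$ in $LE^*$, and (6.1) gives (6.2).

**Lemma 10.** Let $h$ solve $h_{tt}-h_{rr}+2h/r^2=Vh$ on $\mathbb R\times(0,\infty)$. If $|h|\lesssim r^2$ and $|Lh|\lesssim r\langle r\rangle^{-3}$, then $h=0$.

*Proof.* Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. The bounded function $\phi_s=\chi(\sigma-s)h/r^2$ is supported in a forward cone, and $(\Box-V)\phi_s=2\chi'(\sigma-s)Lh/r^2$. Thus $\Box\phi_s\in L^1_{loc}L^2$, so $\phi_s$ has finite energy. By (6.2),

$$\|\phi_s\|_{LE}\lesssim\|\langle r\rangle\chi'(\sigma-s)Lh\|_{L^2(dt\,dr)}\lesssim1.$$

Letting $s\to-\infty$ shows that $Lh\in L^2(\mathbb R\times(0,\rho))$ for every $\rho$. Together with $|Lh|\lesssim r^{-2}$, this shows that the middle term tends to zero as $s\to-\infty$. Hence $h=0$. ∎

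## 7. Critical norms: proofs of Theorems 1 and 3(b)

By time reversal it suffices to consider $t\ge0$.

**Step 1: composition in $B$.** Let $K$ be of cubic type. Let $\phi\in\dot H^1$ be radial with $\partial\phi\in B$. Then

$$|\phi|\lesssim\langle r\rangle^{-3/2},\quad\nabla\phi\in L^{5/2}\cap L^5,\quad\nabla^2\phi\in L^{5/2},\quad\langle r\rangle^{-1}\phi\in H^2\subset B.$$

Write

$$\partial[K(x,\phi)]=\mathcal A_1\,\partial\phi+\mathcal A_2\,\langle r\rangle^{-1}\phi,\tag{7.1}$$

where $\mathcal A_1=\partial_fK(x,\phi)$ and $\mathcal A_2=\big(0,\ \langle r\rangle\int_0^1(\nabla_x\partial_fK)(x,\theta\phi)\,d\theta\big)$.

By the chain rule, $\mathcal A_i\in L^\infty\cap W^{2,5/2}$, with bounded and continuous dependence on $\phi$. By Sobolev embedding, such functions are multipliers on $H^1$ and $H^2$. They are therefore multipliers on $B=(H^1,H^2)_{1/2,1}$. So (7.1) lies in $B$ and depends continuously on $\partial\phi\in B$.

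If $\|\partial(\phi-\phi_L)(t)\|_B\to0$ for a free wave $\phi_L$, then (7.1) tends to zero in $B$. To see this, keep the multipliers $\mathcal A_i$ and approximate the other factors in (7.1) using a free wave with $C_c^\infty$ data. Such a wave and its derivatives tend to zero in $W^{2,10}$, and $W^{2,5/2}\cdot W^{2,10}\subset H^2$.

By Lemma 5(c), it now suffices to prove Theorem 1 for $w$, given $\partial w(0)\in B$.

**Step 2: pointwise bounds.** In the setting of Theorem 1, apply the trace inequality $\|F\|_{L^2(|x|=r)}\lesssim\|F\|_{\dot B^{1/2}_{2,1}}$ to $\nabla\partial w(0)$. Radial symmetry gives $r^2|\nabla\partial w(0)|\lesssim1$, and hence $r|\partial w(0)|\lesssim1$. Also $w(0)$ is bounded, and $b_0\in H^1(0,\infty)$ by Hardy's inequality. So $X(0,\cdot)$ and $\xi_0$ are bounded. Proposition 7 gives $|w|\lesssim\langle r\rangle^{-3/2}$ for all $t\ge0$. In this case set $\mu=0$.

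In the setting of Theorem 3(b), take $\mu$ from Proposition 8. In both cases, for large $t$ and $r\le1$,

$$rw^2\lesssim1,\qquad w^4\lesssim1+\mu(t)r^{-3/2},\qquad w^4\lesssim(1+\mu(t))^2r^{-1}.\tag{7.2}$$

**Step 3: local energy decay.** Write $\mathcal N=(V+U)w$. Then $U\to0$ locally uniformly in $r>0$ as $t\to\infty$. By Lemma 5 and (7.2), $|U|\lesssim r^{-3}$ for $r\ge1$, and $|U|\lesssim1+\mu r^{-3/2}$ for $r\le1$. Consequently

$$|U|\le\big(C\mu(t)+o(1)\langle r\rangle^{-1}\big)r^{-3/2}\qquad(t\to\infty).$$

So $\|Uw\|_{LE^*}\le o(1)\|w\|_{LE}$ on $[T,T']$ as $T\to\infty$, uniformly in $T'$. The norm $\|w\|_{LE}$ is finite on these intervals, by (7.2) and the energy bound. Absorbing the $U$ term in (6.2) gives $w\in LE$ and $\mathcal N\in LE^*$ on $[T,\infty)$. For (Sk) we can then take $T=0$, since $w$ is bounded.

**Step 4: one more derivative.** By Lemma 5 and (7.2),

$$|\nabla[\mathcal N(x,w)]|\lesssim\big(\langle r\rangle^{-3}+\mu r^{-3/2}\big)(|\nabla w|+|w|).$$

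Hence, on $[T,T']$,

$$\|\nabla\mathcal N\|_{LE^*}\lesssim\|w\|_{LE}+\|\mu\|_{L^2(T,\infty)}\|\nabla w\|_{LE},$$

where the last term is absent for (Sk).

For (AN), the last bound in (7.2) and Hardy's inequality give $\|\nabla\mathcal N(t)\|_{L^2}\lesssim(1+\mu(t))^2\|\nabla w(t)\|_{H^1}$. This is locally integrable in time for a strong solution. So $\|\nabla w\|_{LE}$ is finite on $[T,T']$ by (6.1), and the last term can be absorbed when $T$ is large.

In both models, (6.1) now gives $\nabla w\in LE$ and $\nabla\mathcal N\in LE^*$ on $[T,\infty)$. Thus $\partial w$ is bounded and scatters in $H^1$. This proves Theorem 3(b).

**Step 5: smoothing for (Sk).** Since $\mathcal N$ is of cubic type,

$$|\nabla^2[\mathcal N(x,w)]|\lesssim\langle r\rangle^{-3}(|\nabla^2w|+|\nabla w|+|w|)+\langle r\rangle^{-3/2}|\nabla w|^2.$$

Integrate by parts in $\int\langle r\rangle^{-1}|\nabla w|^4$, after mollifying, and use $|w|\lesssim\langle r\rangle^{-3/2}$. This gives

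$$\big\|\langle r\rangle^{-1/2}|\nabla w|^2\big\|_{L^2}\lesssim\big\|\langle r\rangle^{-2}(|\nabla^2w|+|\nabla w|)\big\|_{L^2}.$$

By Steps 3 and 4, $\nabla^2\mathcal N\in LE^*([0,\infty))$.

Let $w_F$ be the free wave with the data of $w$. By (6.1), $\partial(w-w_F)$ is continuous, bounded and scatters in $H^2\subset B$. The free flow is continuous and bounded in $B$. With Step 1, this proves Theorem 1. ∎

## 8. Tails: proof of Theorem 4

Write $\xi[\sigma,\tau]$ for $\xi$ in null coordinates.

**Step 1: the wave zone.** Choose $R\ge1$ so that the solution is static for $\sigma\le-R$. In that region $h=O(r^{-1})$, $X=O(r^{-3})$ and $-\partial_r\xi=S=O(r^{-8})$. Since $\xi\to0$ at infinity, $\xi=O(r^{-7})$ there.

For $r\ge1$ and $\tau>R$, formulas (2.4), (2.7) and (2.5) give in turn

$$|b|\lesssim r^{-1/2},\qquad|S|\lesssim r^{-7/2},\qquad|\xi|\lesssim r^{-5/2}.$$

Integrating $L(r^2b)=2r^2\xi$ outward from $r=R+1$ improves the first bound to $|b|\lesssim r^{-3/2}$. Thus $h$ is bounded, and it converges along outgoing rays, uniformly in $\sigma$. Its limit is $A(\sigma)$, which vanishes for $\sigma\le-R$.

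Lemma 5(b) now gives $S=-\frac43h^3r^{-5}+O(r^{-11/2})$. Since $2\partial_\sigma\xi=S$ and $r=(\tau-\sigma)/2$,

$$\tau^5\xi[\sigma,\tau]\to-\frac{64}3\int_{-\infty}^\sigma A^3\qquad(\tau\to\infty),\tag{8.1}$$

locally uniformly in $\sigma$.

By Propositions 7 and 8, there is $T\ge1$ such that in $\Omega=\{\sigma\ge T\}$ the function $\xi$ is bounded, (2.8) holds, and

$$|f|\lesssim X,\qquad |S|\lesssim\langle r\rangle^{-3}X.\tag{8.2}$$

**Step 2: a compactness statement.** Let $h_\varphi\ne0$ solve $-h''+2h/r^2=Vh$ with $h_\varphi=O(r^2)$ at $0$. Since $V=O(\langle r\rangle^{-6})$, standard ODE asymptotics show that the associated quantity $X_\varphi$ is bounded. So $\xi_\varphi'=O(\langle r\rangle^{-5})$, and $\xi_\varphi$ equals a constant plus $O(\langle r\rangle^{-4})$.

This constant is nonzero, by (2.8) and Lemma 10. Normalize it to be $3$. Then $h_\varphi/r^2\to1$, and $\varphi=h_\varphi/a(r,Q)$.

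*Claim.* Let $t_k\to\infty$, $\lambda_k>0$ and $h_k(t,r)=\lambda_kh(t_k+t,r)$. Scale and translate $b,\xi,X,S$ in the same way. Suppose that, for some constant $\kappa$,

$$|\xi_k-\kappa|\le C\langle r\rangle^{-2}+o(1)\tag{8.3}$$

uniformly on bounded sets. Then $h_k\to\frac\kappa3h_\varphi$ and $\xi_k\to\frac\kappa3\xi_\varphi$ uniformly on bounded sets.

*Proof of the claim.* By (2.8), $X_k\le C'+o(1)$ on bounded sets. The identities $Lb=2\xi-2b/r$ and $\underline Lb=f$ show that the $b_k$ are equi-Lipschitz there. Along a subsequence, $b_k\to b_*$, and by (2.8), $h_k\to h_*$ with $X_*\le C'$.

Because $h\to0$ locally uniformly, $h_*$ solves the linearized equation, and

$$S_k\to S_*=\tfrac12Vb_*+\big(\tfrac12V'+V/r\big)h_*=O(\langle r\rangle^{-5}).$$

This convergence is locally uniform in $r>0$ and bounded near $r=0$. Integrate $\underline L\xi_k=S_k$ inward from a large radius, where (8.3) applies. We obtain, uniformly on bounded sets,

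$$\xi_k\to\xi_*=\kappa+\int_0^\infty S_*(t-s,r+s)\,ds=\kappa+O(\langle r\rangle^{-4}).$$

By (2.8), $h_*-\frac\kappa3h_\varphi$ satisfies the hypotheses of Lemma 10, so it vanishes. Every subsequence has a further subsequence with this limit, which proves the claim.

**Step 3: the decay rate.** Put $\omega_k(\tau)=\min(\tau,k)^5$ and $M_k=\sup_\Omega\omega_k|\xi|<\infty$. We have

$$\int_0^r\rho(\sigma+2\rho)^{-5}d\rho\lesssim r^2\tau^{-2}\sigma^{-3},$$

and $\omega_k(\tau)/\omega_k(\tau')\le(\tau/\tau')^5$ for $\tau'\le\tau$. So (2.8) gives

$$\omega_k(\tau)X\lesssim M_k(\tau/\sigma)^3.\tag{8.4}$$

Since $\tau=\sigma+2r$, (8.2) yields $\omega_k|S|\lesssim M_k(\langle r\rangle^{-3}+\sigma^{-3})$. Integrating in $\sigma$, we obtain for $T\le T'\le\sigma$

$$\omega_k(\tau)\big|\xi[\sigma,\tau]-\xi[T',\tau]\big|\le CM_k\big(\langle r\rangle^{-2}+T'^{-2}\big).\tag{8.5}$$

Suppose that $M_k\to\infty$. Choose $(t_k,r_k)\in\Omega$ at which $\omega_k|\xi|\ge M_k/2$. By (8.1), $\tau^5|\xi|$ is bounded on each strip $T\le\sigma\le T'$. Hence $t_k-r_k\to\infty$. Taking $T'$ large in (8.5) shows that $r_k$ is bounded.

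Put $\lambda_k=\omega_k(t_k)/M_k$. Note that $\omega_k(t_k+s)/\omega_k(t_k)\to1$ locally uniformly in $s$. In (8.5), let $k\to\infty$ and then $T'\to\infty$. This gives (8.3) with $\kappa=0$. The claim implies $\xi_k(0,r_k)\to0$, whereas $|\xi_k(0,r_k)|\ge\frac12-o(1)$. This is a contradiction.

The increasing sequence $M_k$ is therefore bounded, and (8.4) gives $X\lesssim\tau^{-2}\sigma^{-3}$. Since $|u-Q|\le|h|/r\le rX$, the pointwise bound in Theorem 4 follows. Also $|A(\sigma)|\lesssim\sigma^{-3}$ for $\sigma\ge T$, so $A^3$ is integrable.

**Step 4: the coefficient.** Let $k\to\infty$ in (8.5) and combine the result with (8.1). For any $t_k\to\infty$, condition (8.3) then holds with

$$\lambda_k=t_k^5,\qquad\kappa=-\frac{64}3\int_{\mathbb R}A^3.$$

The claim gives $t^5h(t,\cdot)\to\frac\kappa3h_\varphi$ locally uniformly. Finally, $h=(a(r,Q)+o(1))(u-Q)$ locally uniformly in $r>0$, and $t^5|u-Q|\lesssim r$ near the axis. This proves Theorem 4. ∎

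## References

[Ag] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa 2 (1975).

[BCR] P. Bizoń, T. Chmaj, A. Rostworowski, *On asymptotic stability of the Skyrmion*, arXiv:math-ph/0701037.

[CDSS] M. Creek, R. Donninger, W. Schlag, S. Snelson, *Linear stability of the Skyrmion*, arXiv:1603.03662.

[CR] R. Coifman, R. Rochberg, *Another characterization of BMO*, Proc. Amer. Math. Soc. 79 (1980).

[DKM] T. Duyckaerts, C. Kenig, F. Merle, *Classification of radial solutions of the focusing, energy-critical wave equation*, Camb. J. Math. 1 (2013).

[GG] D.-A. Geba, M. Grillakis, *Large data global regularity for the classical equivariant Skyrme model*, arXiv:1707.02917.

[GNR] D.-A. Geba, K. Nakanishi, S. G. Rajeev, *Global well-posedness and scattering for Skyrme wave maps*, arXiv:1106.5750.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer.

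[J] U. Jeong, *Stable soliton resolution for the corotational Skyrme model*, arXiv:2611.05352.

[Je] A. Jensen, *Spectral properties of Schrödinger operators and time-decay of the wave functions. Results in $L^2(\mathbb R^m)$, $m\ge5$*, Duke Math. J. 47 (1980).

[KLS] C. Kenig, A. Lawrie, W. Schlag, *Relaxation of wave maps exterior to a ball to harmonic maps for all data*, Geom. Funct. Anal. 24 (2014).

[La] A. Lawrie, *Conditional global existence and scattering for a semi-linear Skyrme equation with large data*, arXiv:1311.0901.

[Li] D. Li, *Global wellposedness of hedgehog solutions for the (3+1) Skyrme model*, Duke Math. J. 170 (2021); arXiv:1208.4977.

[LO] J. Luk, S.-J. Oh, *Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions*, preprint (2024).

[LR] A. Lawrie, C. Rodriguez, *Conditional stable soliton resolution for a semi-linear Skyrme equation*, Ann. PDE 5 (2019); arXiv:1703.07900.

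[MS] J. Metcalfe, C. Sogge, *Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods*, SIAM J. Math. Anal. 38 (2006).

[MT] J. B. McLeod, W. C. Troy, *The Skyrme model for nucleons under spherical symmetry*, Proc. Roy. Soc. Edinburgh A 118 (1991).

[Sh] R. Shen, *Energy distribution of radial solutions to energy subcritical wave equation with an application on scattering theory*, arXiv:1808.08656.

[SWZ] F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear scalar wave equation*, arXiv:2610.19757.
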